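\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\def\E{\mathbf E}
\def\P{\mathbf P}
\def\Tr{\operatorname{Tr}}
\def\diag{\operatorname{diag}}
\def\eps{\varepsilon}
\def\g{\gamma}
\def\l{\lambda}
\def\vs{\varsigma}
\def\CE{{\cal E}}
\def\CG{{\cal G}}
\def\CL{{\cal L}}
\def\CR{{\cal R}}
\def\st#1{\medskip\noindent{\bf #1.}}
\def\pf{\smallskip{\it Proof.} }

\begin{document}

\title{High Moments of Sparse Wigner Matrices and the Limit Law\\ of the Spectral Norm down to the Logarithmic Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $n\times n$ real symmetric matrices whose entries are independent, with a common symmetric law of variance $1/n$ that may depend on $n$ in an arbitrary way. We assume only that the entries are uniformly small and that the squared norms of the rows stay below $2-\delta$. The constant $2$ is optimal. We prove that the extreme eigenvalues have Tracy--Widom fluctuations of order $n^{-2/3}$ around the spectral radius of the universal cover of the weighted graph of the matrix.

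This gives the limit law of the spectral norm of dilute Wigner matrices at all densities above the sharp threshold $b_*\log n$ for outliers. By a separate argument we prove that the non-trivial extreme eigenvalues of Erd\H os--R\'enyi graphs have Gaussian fluctuations down to the same threshold. Earlier results required at least $n^{\eps}$ non-zero entries per row.
\end{abstract}

\section{Introduction}

The behavior of the spectral norm is one of the oldest questions on Wigner's ensemble of real symmetric matrices $A_{xy}=a_{xy}/\sqrt n$ with independent centered entries of variance one. For the Gaussian Orthogonal Ensemble, the largest eigenvalue satisfies
\[
\lim_{n\to\infty}\P\{n^{2/3}(\l_1-2)\le u\}=F_1(u), \tag{1.1}
\]
where $F_1$ is the Tracy--Widom distribution \cite{TW}. More generally, the rescaled top eigenvalues converge to the points $\mathfrak a_1>\mathfrak a_2>\dots$ of the Airy$_1$ point process.

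Sinai and Soshnikov \cite{SS} approached the universality of (1.1) through the moments $\E\Tr A^{2s}$, regarded as sums over closed walks. Soshnikov \cite{S} reached the scale $s\asymp n^{2/3}$ for symmetric sub-Gaussian entries. Ruzmaikina \cite R treated polynomial tails, and Khorunzhiy \cite{Kh} proved the universality of the high moments of the truncated matrix when $12+\eps$ moments exist. The main work in these papers is to show that the walks passing some edge more than twice are negligible. The optimal tail condition for a fixed law, $u^4\P\{|a|>u\}\to0$, was found by Lee and Yin \cite{LY} with resolvent methods.

When the law depends on $n$, multiple edges cannot be neglected. The basic example is the dilute matrix
\[
A_{xy}=a_{xy}b_{xy}/\sqrt d, \tag{1.2}
\]
where $b$ is the adjacency matrix of an independent Erd\H os--R\'enyi graph $G(n,d/n)$. The norm changes its behavior at $d\asymp\log n$ \cite K. Tikhomirov and Youssef \cite{TY} and Alt, Ducatez and Knowles \cite{ADK1} located the threshold $d=b_*\log n$ below which outliers appear. Below it the extreme eigenvalues of $b$ have Poisson statistics \cite{ADK2}.

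Far above the threshold, the Tracy--Widom law holds for $d\ge n^{1/3+\eps}$ \cite{EKYY,LS}. A Gaussian term appears at $d\asymp n^{1/3}$ \cite{HLY}. He and Knowles \cite{HK} proved that it dominates for $n^\eps\le d\le n^{1/3-\eps}$. Huang and Yau \cite{HY} recovered the Airy process for $d\ge n^\eps$ after a random shift. These works expand the position of the edge in powers of $1/d$, to an order that depends on $\eps$. For $b_*\log n<d\le n^{o(1)}$, every power of $1/d$ is much larger than the fluctuations. To our knowledge, neither the law nor the order of the fluctuations was known in this range.

The aim of this paper is to close this gap. We sum the backtracking parts of the walks exactly, multiple edges included, conditionally on the absolute values of the entries. The sum lives on a tree, and the norm of this tree turns out to be the exact position of the edge.

\section{Main results and scheme of the proof}

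Let $A=A^{(n)}$ be a real symmetric $n\times n$ matrix with zero diagonal and eigenvalues $\l_1\ge\dots\ge\l_n$. The entries $A_{xy}$, $x<y$, are independent and have a common symmetric law depending on $n$. We write $A_{xy}=\sigma_{xy}\sqrt{w_{xy}}$, with uniform signs $\sigma$ independent of $w$, and put $r_x=\sum_yw_{xy}$. We assume that, for a sequence $\eps=\eps_n\to0$ and a fixed $\delta\in(0,1)$,
\[
n\,\E w_{12}\to1,\qquad w_{12}\le\eps, \tag{2.1}
\]
\[
\P\{\max_xr_x>2-\delta\}\to0. \tag{2.2}
\]
We denote by $\P_w$ and $\E_w$ the probability and expectation given $w$.

A {\it path} of length $|\g|=j$ is a sequence $\g=(x_0,\dots,x_j)$ in $\{1,\dots,n\}$ with $x_{i+1}\notin\{x_i,x_{i-1}\}$. The paths starting at $1$ form a tree, in which a path is joined to its one-step extensions and lies over its last point. This is the universal cover of the complete graph. Let $T$ be its adjacency operator, with the weight $\sqrt{w_{xy}}$ on every edge over $\{x,y\}$, and put
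\[
\rho=\rho(w)=\|T\|.
\]

\st{Theorem 2.1} {\it Assume (2.1) and (2.2). Then $\rho\to2$ in probability. For every $k$, the conditional law given $w$ of
\[
n^{2/3}(\l_j-\rho)_{j\le k},\qquad n^{2/3}(-\l_{n+1-j}-\rho)_{j\le k}
\]
converges in probability to the law of two independent copies of $(\mathfrak a_j)_{j\le k}$. In particular, $\P_w\{\|A\|\le\rho+un^{-2/3}\}\to F_1(u)^2$ in probability.}

\st{Theorem 2.2} {\it Let $A$ be given by (1.2), where the law of $a$ is fixed, symmetric and bounded, $\E a^2=1$ and $\E a^4=V_4$. Assume that
\[
\liminf_{n\to\infty}\frac d{\log n}>b_*,\qquad \frac1{b_*}=\sup_{\theta>0}\big(2\theta+1-\E e^{\theta a^2}\big).
\]
Then Theorem 2.1 applies, and there are numbers $\beta_n\to2$ such that
\[
\rho=\beta_n+n^{-1}\Tr A^2-1+o_\P\big((nd)^{-1/2}\big). \tag{2.3}
\]
If $d/n^{1/3}\to0$, then $\sqrt{nd/(2V_4)}\,(\|A\|-\beta_n)$ converges in law to a standard Gaussian variable $\cal N$. If $d/n^{1/3}\to D\in(0,\infty]$, then $n^{2/3}(\|A\|-\beta_n)$ converges in law to $\max(\mathfrak a_1,\mathfrak a_1')+\sqrt{2V_4/D}\,\cal N$, where $\mathfrak a_1'$ is a copy of $\mathfrak a_1$ and the three variables are independent.}

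\medskip
The next theorem has no random signs. It covers the range left by \cite{HK}.

\st{Theorem 2.3} {\it Let $b$ be the adjacency matrix of $G(n,d/n)$, where $d=n^{o(1)}$ and $\liminf d/\log n>1/(\log4-1)$. There are numbers $\beta_n^\pm\to2$ such that, for every $k$, the $2k$ variables
\[
\sqrt{n/2}\,\big(\l_{j+1}(b)-\beta_n^+\sqrt d\big),\qquad \sqrt{n/2}\,\big(-\l_{n+1-j}(b)-\beta_n^-\sqrt d\big),\qquad 1\le j\le k,
\]
converge jointly in law to $({\cal N},\dots,{\cal N})$.}

\medskip
Theorem 2.1 will follow from our main technical statement, on high moments.

\st{Theorem 2.4} {\it Assume (2.1) and (2.2). There are sets ${\cal W}_n$ with $\P\{w\in{\cal W}_n\}\to1$ and, for every sequence $w\in{\cal W}_n$, events $\Omega$ with $\P_w(\Omega)\to1$, such that
\[
M_n^{\vs}(u)=\E_w\Big[1_\Omega\prod_{i=1}^k\Tr\,(\vs_iA/\rho)_+^{\,u_in^{2/3}}\Big] \tag{2.4}
\]
converges for all $k$, $u_i>0$ and $\vs_i=\pm1$. The limit is finite and depends neither on the law of the entries nor on $w$. It is the product of the limits for the groups $\{i:\vs_i=1\}$ and $\{i:\vs_i=-1\}$.}

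\medskip
{\it Remarks.} 1. The constant $2$ in (2.2) cannot be increased. By \cite{TY}, the norm of (1.2) stays away from $2$ when $d\to\infty$ and $\max r_x\ge2+\delta$. For $a=\pm1$ we have $b_*=1/(\log4-1)$, which is the threshold of \cite{TY,ADK1}.

2. A fixed symmetric law with $u^4\P\{|a|>u\}\to0$ satisfies (2.1) and (2.2) after a truncation, by Bennett's inequality. Thus one criterion covers both dense and sparse matrices.

3. Bilu and Linial \cite{BL} asked for signings of a regular graph whose norm does not exceed that of the covering tree. By Theorem 2.1, a typical graph $G(n,d/n)$ above the threshold has such signings, and their proportion tends to $F_1(0)^2\approx0.69$. The same proportion of random regular graphs are Ramanujan \cite{HMY}.

\medskip
Let us outline the proofs. A closed walk either closes on the covering tree or reduces to a non-backtracking cycle. Summing over the walks with the same cycle replaces $w_{xy}$ by an effective weight $t_{xy}(z)$. We show that these weights remain comparable to $w$ down to $z=\rho$, and that their growth rate along paths is $1-(2+o(1))\sqrt{z-\rho}$. Both facts are proved without computing $\rho$, so no expansion in $1/d$ is needed. It remains to count cycles that together pass each edge an even number of times. For Theorem 2.3 we show instead that the extreme eigenvalue is not isolated, and then apply the Efron--Stein inequality to a smoothed edge.

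The reduction to non-backtracking walks and to cubic diagrams comes from Feldheim and Sodin \cite{FS}. Sodin \cite{So} applied it to signed regular graphs of large girth, and Liu and Zou \cite{LZ} to deterministic variance profiles. Lemma 3.1 and formula (5.1) are forms of the weighted Ihara--Bass identity \cite{WF,An}. Our encoding of walks is in the tradition of \cite{FK,SS}. The separation of typical and exceptional neighbors in Lemmas 3.4 and 6.1 follows an idea of \cite{ADK3}.

\section{Walks, trees and classes of equivalence}

Constants $C,c>0$ do not depend on $n$. For $v\in\mathbb R^n$ we put $\bar v=n^{-1}\sum v_x$ and $\|v\|_q=(n^{-1}\sum|v_x|^q)^{1/q}$. The operator norms are denoted in the same way, with $\|\cdot\|=\|\cdot\|_2$. A vector that is bounded in every norm $\|\cdot\|_q$, $q<\infty$, has entries at most $n^{o(1)}$. The matrix $\Pi$ has all entries $1/n$. For a symmetric matrix $t$ and a path $\g$ we write $t_\g=\prod_it_{x_{i-1}x_i}$.

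Deterministic statements concern arbitrary sequences of weights. Hence their error terms are uniform whenever the errors in their hypotheses are.

\subsection{Closed walks and the covering tree}

Let $G_x(z)$ be the diagonal entry of $(z-T)^{-1}$ at a vertex over $x$. Let $g_{xy}(z)$ be the same entry after the edge to the neighbor over $y$ is removed. These are odd power series in $1/z$. Their coefficients count closed walks, so they are non-negative and increase with $w$. The number $\rho$ is the least one such that all $G_x$ converge for $|z|>\rho$. At $z=\rho$ we take monotone limits. The Schur formula gives
\[
\frac1{G_x}=z-\sum_yw_{xy}g_{yx},\qquad \frac1{g_{xy}}=z-\sum_{u\ne y}w_{xu}g_{ux}. \tag{3.1}
\]
If $\max r_x\le2$, induction on the depth of the tree shows that $g,G\le1$ for $z\ge3$, and so $\rho\le3$.

Put $t_{xy}(z)=w_{xy}g_{xy}g_{yx}$. It follows from (3.1) that
\[
g_{xy}=G_x(1-t_{xy}),\qquad \frac{t_{xy}}{(1-t_{xy})^2}=w_{xy}G_xG_y,\qquad w_{xy}g_{yx}^2=t_{xy}\frac{G_y}{G_x}. \tag{3.2}
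\]
The entry of $(z-T)^{-1}$ between the ends of a lift of a path $\g$ is therefore
\[
G_{x_0}\prod_{i=1}^j\sqrt{w_{x_{i-1}x_i}}\,g_{x_ix_{i-1}}=\sqrt{G_{x_0}G_{x_j}t_\g}. \tag{3.3}
\]
A path of positive length is a {\it cycle} with {\it root} $x_0$ if $x_j=x_0$ and $x_{j-1}\ne x_1$. For a cycle, $\sqrt{t_\g(z)}$ equals the product over $i$ in (3.3). It is thus a power series in $1/z$ with non-negative coefficients and with the parity of $|\g|$. We write $[z^{-s}]$ for the coefficient of $z^{-s}$.

\st{Lemma 3.1} {\it For $s\ge1$,}
\[
\Tr A^s=[z^{-s-1}]\sum_xG_x(z)+\sum_{{\rm cycles}\ \g}\frac s{|\g|}\,\sigma_\g\,[z^{-s}]\sqrt{t_\g(z)}.
\]

\pf The first term counts the closed walks whose lift is closed. Extend any other closed walk periodically and lift it. The lift moves to infinity along a line of the tree, advancing by some $j$ edges per period, and the line projects to a cycle of length $j$. Cut the walk at the last visit to each vertex of the line. Each piece is a step $x_{i-1}\to x_i$ followed by a closed walk that does not cross back. The pieces of this form have the generating function $A_{x_{i-1}x_i}g_{x_ix_{i-1}}$. Exactly $j$ of the $s$ cyclic shifts of the walk start at a cut, which gives the factor $s/j$. $\square$

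\subsection{Typical weights}

The four lemmas of this subsection are proved in Section 5. Put $K=3/\delta$ and $C_0=2K^2$. We call $w$ {\it tame} if $\max w_{xy}\le\eps$, $\max r_x\le2$ and $\|w-\Pi\|\to0$. A symmetric matrix $t$ is {\it admissible} if $0\le t_{xy}\le C_0w_{xy}$ and $\|t-\alpha\Pi\|\to0$ for some $\alpha=\alpha_n\in[1/20,2]$. Let $P_j(x,y)$ be the sum of $t_\g$ over the paths of length $j$ from $x$ to $y$.

\st{Lemma 3.2} {\it Let $w$ be tame and $t$ admissible. There are a number $\mu(t)=\alpha+o(1)$ and a real vector $\psi$ such that, for each $1<q<\infty$ and uniformly in $j\ge1$,}
\[
\|\psi-1\|_q\to0,\qquad \|P_j-\mu^j\psi\psi^{\sf T}/n\|_q\le(o(1))^j.
\]

Put $t_{xy}(z,z')=\sqrt{t_{xy}(z)t_{xy}(z')}$ and $\mu(z,z')=\mu(t(z,z'))$.

\st{Lemma 3.3} {\it Let $w$ be tame, $\rho\le z_*\le3$ and $\max G_x(z_*)\le K$. Let $z_*\le z\le z'\le4$ and $q<\infty$.

(a) The matrix $t(z,z')$ is admissible, $z\ge2-o(1)$, $\bar G(z)\le1+o(1)$, and
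\[
\|G(z)-G(z')\|_q\le C_q\sqrt{z'-z},\qquad 1-\mu(z',z')\ge c(z'-z).
\]

(b) If $z_*=\rho$, then $\rho\to2$, $\|G(\rho)-1\|_q\to0$ and $\mu(\rho,\rho)=1$. If also $z'-\rho\to0$, then}
\[
\bar G(\rho)-\bar G(z)=(1+o(1))\sqrt{z-\rho},\qquad 1-\mu(z,z')=(1+o(1))\big(\sqrt{z-\rho}+\sqrt{z'-\rho}\big).
\]

\st{Lemma 3.4} {\it There are sets $\CG_n$ of tame weights with $\max G_x(\rho)\le K$ such that $\P\{w\notin\CG_n\}\le\P\{\max r_x>2-\delta\}+n^{-c}$.}

\medskip
For $w\in\CG_n$, the {\it working weights} are the matrices $t(z,z')$ and $t(z)/\mu(z,z)$ with $z,z'\in[\rho,\rho+n^{-1/4}]$. They are admissible. By Lemma 3.2 there is a deterministic integer $L=o(\log n)$ such that $(C_0\eps)^L\le n^{-8}$ and, for all working weights,
\[
P_j(x,y)=\frac{\mu^j}n\big(\psi_x\psi_y+O(n^{-2})\big)\le\frac{\mu^j}n\Psi_x\Psi_y,\qquad j>L, \tag{3.4}
\]
where $\Psi=1+|\psi|$. Note that $C^L=n^{o(1)}$. We call a path {\it heavy} if $(C_0w)_\g\ge n^{-0.7}$. Heavy paths have length at most $L$, and their subpaths are heavy.

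\st{Lemma 3.5} {\it With probability tending to one, any two points (possibly equal) are joined by at most $n^{o(1)}$ heavy paths, and the sum of $(C_0w)_\g$ over the simple cycles of length at most $2L$ is at most $n^{o(1)}$.}

\subsection{Classes of equivalence and their weights}

Put $\kappa=1/200$ and $J=\lfloor n^{1/3+\kappa}\rfloor$. A {\it system} is either a $k$-tuple of cycles, or a pair of paths with the same start and the same end. In the second case we set $k=4$. We require that all lengths lie in $[1,J]$ and that each edge is passed an even number of times in total. The weight of a system is $\prod_i\sqrt{t_{\g_i}}$.

Let $\Gamma$ be the graph formed by the edges of a system. Its {\it nodes} are the ends of the paths and the vertices of degree at least three. They divide $\Gamma$ into {\it chains}. A chain is {\it long} if it has more than $L$ edges, and {\it short} otherwise. Let $V$, $E$ and $E'$ be the numbers of nodes, chains and long chains. We define the {\it excess} and the {\it defect} by
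\[
h=E-V,\qquad \Delta=3h+k-E'.
\]
We have $h\ge0$ for cycles and $h\ge-1$ for pairs. Summing over the nodes gives $\sum(\deg v-3)=3h-E$ and $\sum(3-\deg v)_+\le k$. Hence
\[
E\le3h+k,\qquad \Delta\ge\sum_v(\deg v-3)_++(E-E').
\]
Call a node {\it bad} if it has degree at least four or meets a short chain. It follows that the degrees of the bad nodes add up to at most $6\Delta$.

A class of equivalence is given by $V,E,E'$ and a permutation invariant set $\CL\subset\mathbb N^{E'}$ that contains the vector of lengths of the long chains.

\st{Lemma 3.6} {\it There are sets ${\cal W}_n\subset\CG_n$, of probability tending to one, on which Lemma 3.5 and the following estimate hold. For fixed $k$ and all working weights, the total weight of each class is at most
\[
C^E\Big(\frac En\Big)^hn^{o(1)\Delta}\,E^{\min(h,6\Delta)}\sum_{\ell\in\CL}\mu^{\ell_1+\dots+\ell_{E'}}. \tag{3.5}
\]
The bound persists if each root $x$ carries a factor $\chi_x\ge0$, where $\chi$ is bounded in every norm $\|\cdot\|_q$, $q<\infty$. If $\Delta=0$, the systems that pass some chain more than twice satisfy (3.5) with an extra factor $1/n$.}

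\pf {\it Runs.} Fix $\Gamma$ and its nodes. A {\it run} is a path $\g$ in $\Gamma$ from a node to a node $v$. We give it the weight $(t_\g\deg v)^{1/2}$. We claim that the runs from a given node have total weight at most $n^{o(1)}\sqrt E$.

Cut a run successively into shortest non-heavy pieces and a final heavy piece. A non-heavy piece is a heavy path followed by an edge of $\Gamma$. By Lemma 3.5, the sum of $\sqrt{t_\g}$ over such pieces with a given start is at most $2kJn^{-0.35+o(1)}\le1/2$. For the final piece we use the Cauchy--Schwarz inequality, with $\sum t_\g\le\sum_{j\le L}(2C_0)^j$ and $\sum\deg v\le n^{o(1)}E$. This proves the claim. Since $(C_0\eps)^{L/2}\le n^{-4}$, it also shows that the runs beginning with a long chain have total weight at most $1/n$.

{\it Systems with a given graph.} Go through the paths in order. Call the first two passages of each chain {\it essential}. These $2E$ passages contribute the product $t_\Gamma$ of the weights of all edges of $\Gamma$. The other passages form maximal runs, each of which starts a path or follows an essential passage. Let $f$ be the number of these runs that begin with a short chain.

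Each visit to a node that is not an end of a path uses two different edges. So its first two arrivals, and the departures that follow them, are essential. Hence $f\le2E-2(V-k)+k=2h+3k$. Moreover, the $f$ runs start at bad nodes, and a node $v$ has at most $2\deg v$ essential arrivals. Hence $f\le12\Delta+k$, and $f=0$ if $\Delta=0$.

At the cost $C^E$ we fix the starting nodes, the number of essential passages in each path, the places of the runs, and which runs begin with a short chain. The product of $(\deg({\rm start})\deg({\rm end}))^{1/2}$ over the essential passages is $\prod_v(\deg v)^{\deg v}$. Each essential passage starts where the preceding passage or run ends, or at the start of a path. Therefore
\[
\prod_{\rm essential}\deg({\rm start})\le(2E)^k\prod_v(\deg v)^{\deg v}\prod_{\rm runs}\deg({\rm end})^{1/2}.
\]
We may thus give each essential passage the weight $1/\deg({\rm start})$, and each run the weight defined above, and sum step by step. The systems with graph $\Gamma$ have total weight at most
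\[
C^En^{o(1)\Delta}E^{\min(h,6\Delta)}\,t_\Gamma\prod_v(\deg v)^{\deg v}. \tag{3.6}
\]
A run that begins with a long chain gives an extra factor $1/n$.

{\it Sum over the graphs.} Label the nodes, and the ends of chains at each node. This can be done in $V!\prod(\deg v)!$ ways. A {\it scheme} consists of a sequence of degrees, a pairing of the labelled ends, and the choice of the short chains. There are at most $8^E(2E)^E$ schemes. Since $\prod(\deg v)^{\deg v}/(\deg v)!\le e^{2E}$ and $E^V/V!\le e^E$, the combinatorial factors give $C^EE^h$.

Fix a scheme and $\ell\in\CL$. We bound the long chains by (3.4). A node that is not bad gives at most $\sum_x\Psi_x^3(1+\chi_x)^k\le Cn$. At the bad nodes we use $\Psi,\chi\le n^{o(1)}$, at the total cost $n^{o(1)\Delta}$. Suppose that the $E_s=E-E'$ short chains meet $V_s$ nodes. Let $n^{V_s-E_s}Y$ be the sum of $\prod C_0w_{xy}$ over all their injective placements. By independence, $\E Y\le(L(2C_0)^L)^{E_s}$.

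By Markov's inequality, with probability $1-O(1/\log n)$ the average of $Y$ over the schemes exceeds this bound by at most a factor $2^E\log n$, simultaneously for all $V$, $E$ and $E_s\ge1$. This event, Lemma 3.5 and $\CG_n$ define ${\cal W}_n$. The powers of $n$ combine to $n^{V-E}$, and (3.5) follows. $\square$

\section{Estimates of moments and proofs of Theorems 2.1, 2.2 and 2.4}

Fix a sequence $w\in{\cal W}_n$ and put $z_a=\rho\exp(an^{-2/3})$. For a cycle $\g$, let $\nu_\g$ be the positive measure with Laplace transform $\int e^{-au}d\nu_\g(u)=\sqrt{t_\g(z_a)}$. Let $\vs=\pm1$, and let $\varphi$ be continuous with compact support in $(0,\infty)$. By Lemma 3.1,
\[
Z=\sum_{s\ge1}\frac{\vs^s}s\,\varphi(sn^{-2/3})\Tr(A/\rho)^s=Z^{(1)}+\sum_\g\sigma_\g c_\g,\qquad c_\g=\frac{\vs^{|\g|}}{|\g|}\int\varphi\,d\nu_\g, \tag{4.1}
\]
where $Z^{(1)}$ is the term of the tree. Given $\theta>0$, we split the sum over the cycles into three parts:
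\begin{itemize}
\item $Z^{(2)}$ contains the cycles with $|\g|>J$;
\item $Z^{(3)}$ contains those with $|\g|\le\theta n^{1/3}$;
\item $Z^{(4)}$ contains those with $\theta n^{1/3}<|\g|\le J$.
\end{itemize}

\subsection{Limit of $Z^{(1)}$}

Put $m_s=\rho^{-s}[z^{-s-1}]\bar G$. By Lemma 3.3(b), for $a>0$,
\[
n^{1/3}\sum_sm_s\big(1-e^{-asn^{-2/3}}\big)=n^{1/3}\big(\rho\bar G(\rho)-z_a\bar G(z_a)\big)\to2\sqrt{2a}.
\]
By the continuity theorem, the measures $n^{1/3}\sum m_s\delta_{sn^{-2/3}}$ converge vaguely on $(0,\infty)$ to $\sqrt{2/\pi}\,u^{-3/2}du$. Hence $Z^{(1)}\to\sqrt{2/\pi}\int\varphi(u)u^{-5/2}du$.

\subsection{Estimate of $Z^{(2)}$}

We first use (3.5) with $\mu=1$. The chains have total length at most $kJ$, so the last sum there is at most $(kJ)^{E'}/E'!\le e^E(kJ/E)^{3h+k-\Delta}$. The weight of a class is then at most
\[
n^kC^E\Big(\frac{n^{3\kappa}}{E^2}\Big)^h\Big(\frac{n^{o(1)}E}J\Big)^\Delta E^{\min(h,6\Delta)}.
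\]
For $h>n^{4\kappa}$ this is at most $n^k(n^{3\kappa+o(1)}/h)^h$. For $h\le n^{4\kappa}$, the product of the last two factors is at most one. Consequently,
\[
\sum_{{\rm systems},\ h>n^{4\kappa}}\prod_i\sqrt{t_{\g_i}}=o(1),\qquad \sum_{\rm all\ systems}\prod_i\sqrt{t_{\g_i}}\le\exp(Cn^{3\kappa/2}). \tag{4.2}
\]
Since $|c_\g|\le C\sqrt{t_\g(\rho)}$, we may discard $h>n^{4\kappa}$ in the next two subsections.

Let $B(z)$ be the matrix on oriented edges whose entry from $(u,x)$ to $(x,y)$, $y\ne u$, is $A_{xy}g_{yx}(z)$. Then $\Tr B(z)^j=\sum_{|\g|=j}\sigma_\g\sqrt{t_\g(z)}$. Take $a=n^{3\kappa/2}$, $|z|=z_a$ and $J/2\le j\le J$. We have $|g_{yx}(z)|\le g_{yx}(z_a)$. Applying (4.2) to pairs of paths and to the weights $t(z_a)/\mu(z_a,z_a)$, we bound the Hilbert--Schmidt norm:
\[
\E_w\|B(z)^j\|_{\rm HS}^2\le Cn\,\mu(z_a,z_a)^j\exp(Cn^{3\kappa/2})\le\exp(-cn^{7\kappa/4}).
\]
The squared norm is subharmonic in $1/z$. So its maximum on $|z|=z_{a+1}$ is at most $Cn$ times its mean on $|z|=z_a$. Thus, for some $c>0$, the event
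\[
\Omega=\big\{\|B(z)^j\|_{\rm HS}\le\exp(-cn^{7\kappa/4})\ \hbox{ for }|z|=z_{a+1},\ J/2\le j\le J\big\}
\]
has probability tending to one. Each $j>J$ is a sum of at least two integers from $[J/2,J]$, so on $\Omega$ the same bound holds for $|\Tr B(z)^j|$. Only $j\le s\le Cn^{2/3}$ occur in (4.1), and Cauchy's formula costs a factor $(z_{a+1}/\rho)^s\le\exp(Cn^{3\kappa/2})$. Hence $Z^{(2)}=o(1)$ uniformly on $\Omega$.

\subsection{Estimate of $Z^{(3)}$}

A mixed moment of order $k$ of variables $Z^{(3)}$ and $Z^{(4)}$ is the sum of $\prod c_{\g_i}$ over systems of $k$ cycles. For the systems of excess $h\le n^{4\kappa}$ we put $a=h+1$ and use
$|\varphi(u)|\le C^a(e^{-au}-e^{-(a+1)u})$. By (3.2), the derivative of $\log t_{xy}$ with respect to $\log(G_xG_y)$ is $(1-t_{xy})/(1+t_{xy})\le1$. Therefore
\[
|c_\g|\le C^an^{-1/3}\sqrt{t_\g(z_a)}\ \frac1{|\g|}\sum_{i=1}^{|\g|}\chi_{x_i},\qquad \chi_x=n^{1/3}\log\frac{G_x(z_a)}{G_x(z_{a+1})}. \tag{4.3}
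\]
By Lemma 3.3(a), $\chi$ is bounded in every norm $\|\cdot\|_q$. A change of the roots preserves the excess and the lengths of the cycles. So we can replace the average in (4.3) by the value of $\chi$ at the root.

Now apply (3.5), with $\sum_\ell\mu(z_a,z_a)^\ell\le Cn^{1/3}a^{-1/2}$. The systems with given $h$ and $\Delta$ contribute at most
\[
C^a\Big(\frac an\Big)^hn^{-k/3}\Big(\frac{n^{1/3}}{\sqrt a}\Big)^{3h+k-\Delta}\big(n^{o(1)}a^6\big)^\Delta\le C^{h+1}(h+1)^{-h/2}\,n^{-\Delta/6}. \tag{4.4}
\]
This is summable in $h$, and the terms with $\Delta\ge1$ vanish in the limit. In the moments of $Z^{(3)}$ all chains have length at most $\theta n^{1/3}$, so the term with $\Delta=0$ is also at most $C_h\theta$. Thus, for even $k$,
\[
\lim_{\theta\to0}\limsup_{n\to\infty}\E_w(Z^{(3)})^k=0. \tag{4.5}
\]

\subsection{Moments of $Z^{(4)}$}

Consider $\E_w\prod_{i\le k}Z_i^{(4)}$, where $Z_i$ corresponds to $(\varphi_i,\vs_i)$. Here (4.3) holds trivially with $\chi\equiv1/\theta$, so (4.4) applies. By Lemma 3.6, only the systems with $\Delta=0$ that pass each chain exactly twice remain. Their roots are distinct and have degree two, the other nodes have degree three, and $E=3h+k$.

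Such a system is determined by three things: its {\it diagram}, that is, the isomorphism class of the multigraph of chains together with the $k$ rooted walks on it; the lengths $\ell_e$ of the chains; and an injective map of the subdivided diagram to $\{1,\dots,n\}$. There are finitely many diagrams for each $h$, so by (4.4) it suffices to treat one of them. By (3.5), the terms with some $\ell_en^{-1/3}\notin[\eta,1/\eta]$ contribute $O(\eta)$.

Let $\ell_en^{-1/3}\to u_e\in(0,\infty)$, and let $p_i=\lim|\g_i|n^{-1/3}$. We claim that, for fixed $a_i\ge0$,
\[
n^h\sum_{\rm injective\ maps}\ \prod_i\sqrt{t_{\g_i}(z_{a_i})}\ \to\ \prod_i\exp\big(-p_i\sqrt{2a_i}\big). \tag{4.6}
\]
A chain $e$ passed by $\g_i$ and $\g_j$ carries the weights $t(z_{a_i},z_{a_j})$. By Lemma 3.3(b), the corresponding factor $\mu^{\ell_e}$ tends to $\exp(-u_e(\sqrt{2a_i}+\sqrt{2a_j}))$. If we sum over all maps that send each chain to a path, then (3.4) gives (4.6), because each node contributes $(1+o(1))n$.

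It remains to show that the non-injective maps contribute $o(n^{-h})$. For this we increase the weights to $t(\rho)$. Take two points with the same image, at the least possible distance. If this distance is two, then two ends of chains leave a node by the same edge. The factor of that node is then at most $\sum_{x,y}t_{xy}^2\Psi_x\Psi_y^2\le C\eps n$.

Otherwise, cut the chains at the two points and identify the points. This raises the excess to $h+1$. Each piece longer than $L$ gives $n^{-1+o(1)}$, and there are at most two other pieces. If these contain a cycle, its image is simple by minimality, and we use Lemma 3.5. The remaining short pieces are summed using $\sum_yt_{xy}\le2C_0$. We get $n^{-h-1+o(1)}$ for each of the $O(n^{2/3})$ pairs of points. This proves (4.6).

Let ${\cal S}_p$ be the law with Laplace transform $e^{-p\sqrt{2a}}$. By (4.6), the measure $n^h\sum\bigotimes_i\nu_{\g_i}$ converges weakly to $\bigotimes_i{\cal S}_{p_i}$. The sequence of lengths was arbitrary, so the convergence is locally uniform in $(u_e)$. Since $n^{-h-k/3}=n^{-E/3}$, the sum over the lengths is a Riemann sum. If some chain is shared by two cycles with different signs $\vs_i$, it contains the factor $(-1)^{\ell_e}$ and tends to zero. Otherwise it tends to
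\[
\int_{\min p_i>\theta}\ \prod_{i=1}^k\Big(\frac1{p_i}\int\varphi_i\,d{\cal S}_{p_i}\Big)\prod_edu_e.
\]
In the second case, cycles of different signs share no node either, because the degrees are at most three. So $\E_w\prod Z_i^{(4)}$ has a universal limit, which factorizes between the two signs.

\subsection{Proof of Theorems 2.4 and 2.1}

By the preceding subsections, (4.5) and H\"older's inequality, $\E_w[1_\Omega\prod Z_i]$ has a universal limit with the same factorization. With $u_i=s_in^{-2/3}$,
\[
\E_w\Big[1_\Omega\prod_iZ_i\Big]=\sum_{\vs'}\ \sum_{s_1,\dots,s_k}M_n^{\vs'}(u)\prod_i\frac{(\vs_i\vs_i')^{s_i}\varphi_i(u_i)}{s_i}. \tag{4.7}
\]
The functions $M_n^{\vs'}$ are Laplace transforms of positive measures, hence non-negative and convex. Summing (4.7) over $\vs$ shows that their local averages over even $s_i$ are bounded. By convexity they are locally bounded and locally Lipschitz, uniformly in $n$. So the oscillating terms $\vs'\ne\vs$ vanish in the limit, and $\int M_n^\vs(u)\prod\varphi_i(u_i)u_i^{-1}du$ converges. Equicontinuity gives pointwise convergence. Theorem 2.4 is proved.

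Consider the two point processes $\{2n^{2/3}\log(\pm\l_j/\rho):\pm\l_j>0\}$. By Theorem 2.4 and the continuity theorem, their joint moment measures on $\Omega$ converge vaguely to universal limits that factorize. The case $k=1$ shows that no point escapes to $+\infty$.

To identify the limits, take $A_{xy}=\pm n^{-1/2}$. Then $\rho=2\sqrt{1-2/n}$, and each of the two processes converges to the Airy$_1$ process by Soshnikov's theorem \cite S. All moments are bounded, so the limits are the moment measures of two independent Airy$_1$ processes. These measures determine the law, since the correlation functions are Pfaffians and obey Hadamard's bound. As $\rho\to2$, Theorem 2.1 follows.

\subsection{Proof of Theorem 2.2}

Here $\eps=C/d$. Chernoff's bound gives
\[
\P\{r_1>2-\delta\}\le\exp\big(-d\,((2-\delta)\theta+1-\E e^{\theta a^2})\big)\le n^{-1-c} \tag{4.8}
\]
for suitable $\delta,\theta>0$. So (2.2) holds and $\P\{w\notin\CG_n\}\le n^{-c}$.

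Let $w\in\CG_n$, and evaluate $t,g,G$ at $\rho$. Let $S_{xy}\ge0$ be the limit, along a common sequence $\xi\uparrow1$, of $(1-\xi)\sum\xi^{|\g|}t_\g$, where the sum is over the paths beginning with $(x,y)$. Since $\mu=1$, we have $S_x=\sum_yS_{xy}=\bar\psi\psi_x$ and $S_{xy}=t_{xy}(S_y-S_{yx})$. Let $\pi_{xy}$ be the probability vector proportional to $G_xS_{xy}$, and let $\pi_x=\sum_y\pi_{xy}$. By (3.2) and Lemmas 3.2 and 3.3,
\[
\pi_{xy}=w_{xy}g_{xy}^2(\pi_y-\pi_{yx}),\qquad \|(n\pi_x-1)_x\|_q\to0. \tag{4.9}
\]

Let $w'\in\CG_n$ be another weight, with $g'$ evaluated at $\rho'=\rho(w')$. Averaging the second equation (3.1) for $w'$ against $\pi$ gives
\[
\rho'=\sum_{x,y}\big(\pi_{xy}/g'_{xy}+w'_{xy}(\pi_y-\pi_{yx})g'_{xy}\big).
\]
For $w'=w$ this reads $\rho=2\sum\pi_{xy}/g_{xy}$. From (4.9) and $1/g'+g'/g^2\ge2/g$ we obtain
\[
\rho'-\rho\ge\sum_{x,y}(w'_{xy}-w_{xy})(\pi_y-\pi_{yx})g'_{xy}. \tag{4.10}
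\]
The same holds with $w$ and $w'$ exchanged. So the function $\rho-\bar r$ on $\CG_n$ is Lipschitz for the distance $\sum|w_{xy}-w'_{xy}|$, with constant $n^{-1+o(1)}$. Extend it to a function $F$ of all weights with the same constant.

Let $w'$ be obtained by resampling one entry $w_{xy}$. If $w,w'\in\CG_n$, then (4.9) and (4.10) give
\[
|F(w)-F(w')|\le\frac Cn|w_{xy}-w'_{xy}|\,(\eta_x+\eta_y+\eta'_x+\eta'_y),\qquad \eta_x=|n\pi_x-1|+|G_x-1|+\eps.
\]
We have $(w_{xy}-w'_{xy})^2\le\eps(w_{xy}+w'_{xy})$ and $\|\eta\|_2\to0$. So these pairs contribute to the Efron--Stein sum at most
\[
C\eps n^{-2}\,\E\Big[1_{\CG_n}\sum_x(r_x+1)\eta_x^2\Big]=o(\eps/n).
\]
The other pairs contribute at most $\eps n^{-1+o(1)}\E[(\bar r+1)1_{w\notin\CG_n}]$, which is $o(\eps/n)$ by the Cauchy--Schwarz inequality. Hence ${\rm Var}\,F=o(1/(nd))$. Since $\bar r=n^{-1}\Tr A^2$, this is (2.3) with $\beta_n=\E F+1$.

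The variable $\bar r$ is a sum of independent terms, with variance at most $2V_4/(nd)$. For $d=o(n)$ it is asymptotically Gaussian with this variance. It is a function of $w$, while Theorem 2.1 holds conditionally on $w$. This gives the two limit laws, including the independence. Theorem 2.2 is proved.

\section{Background statements and auxiliary estimates}

\subsection{Proof of Lemma 3.2}

For small $\xi$, let $S_x$ be the sum of $(\xi t)_\g$ over the paths from $x$ to a fixed point, and let $S_{xy}$ be its part over the paths beginning with $(x,y)$. Then $S_{xy}=\xi t_{xy}(S_y-S_{yx})$. Solving for $S_{xy}$ and summing over $y$, we get
\[
\sum_{j\ge0}\xi^jP_j=Q(\xi)^{-1},\qquad Q_{xx}=1+\sum_y\frac{\xi^2t_{xy}^2}{1-\xi^2t_{xy}^2},\qquad Q_{xy}=\frac{-\xi t_{xy}}{1-\xi^2t_{xy}^2}. \tag{5.1}
\]
The matrix $t-\alpha\Pi$ is bounded in the norms $\|\cdot\|_1$ and $\|\cdot\|_\infty$. By interpolation it tends to zero in $\|\cdot\|_q$. So on a fixed disc $|\xi|\le R$, $R>40$, we have $Q=U^{-1}-\xi\alpha\Pi$, where $U(\xi)$ is symmetric and analytic and $\|U-1\|_q\to0$. With $v=U\mathbf1$,
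\[
Q^{-1}=U+\frac{\xi\alpha\,vv^{\sf T}/n}{1-\xi\alpha\bar v}.
\]
By Rouch\'e's theorem the denominator has exactly one zero $1/\mu$ in the disc. It is real, and $\mu=\alpha+o(1)$. The polar part of $Q^{-1}$ is $\psi\psi^{\sf T}/(n(1-\mu\xi))$, where $\psi=(1+o(1))v(1/\mu)$. The regular part equals $1-\Pi+o(1)$ on $|\xi|=R$. Since $R$ is arbitrary, Cauchy's inequalities prove the lemma. $\square$

\medskip
We also need the variation of $\mu$. Let $t,t'$ be admissible, and suppose that
\[
\log(t_{xy}/t'_{xy})=(1+O(\eps))(v_x+v_y)/2,\qquad 0\le v\le C,\qquad \|v-\bar v\|_2=o(\bar v).
\]
Then
\[
\log(\mu(t)/\mu(t'))=(1+o(1))\bar v. \tag{5.2}
\]
Indeed, the entrywise geometric interpolation between $t$ and $t'$ is admissible. Along it $Q(1/\mu)\psi=0$, and hence $\psi^{\sf T}(dQ)\psi=0$. This reads
\[
\sum_{x,y}\big(\mu^{-1}t_{xy}\psi_x\psi_y+O(\eps w_{xy}(\psi_x^2+\psi_y^2))\big)(d\log t_{xy}-d\log\mu)=0.
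\]
The vector $(\mu^{-1}\psi_x(t\psi)_x)_x$ tends to $1$ in $\|\cdot\|_2$, and (5.2) follows.

\subsection{Proof of Lemma 3.3}

By (3.1) and (3.2), $1/G_x=z-(wG)_x+O(\eps)$. Since $G$ is bounded and $\|w-\Pi\|\to0$, this gives
\[
\|G-\bar G\|_q\to0,\qquad \bar G+1/\bar G=z+o(1). \tag{5.3}
\]
In particular $z\ge2-o(1)$. If $\bar G(z)>1$, then $\bar G=1$ at some point of $(z,3]$. By (5.3) that point is $2+o(1)$, so $z=2+o(1)$ and $\bar G(z)=1+o(1)$. By (3.2), $t(z,z')$ is admissible with $\alpha=\bar G(z)\bar G(z')$.

Let $z<z'$ and $f_x=\sqrt{G_x(z)G_x(z')}$. The resolvent identity for $T$, (3.3) and Lemma 3.2 give
\[
G_x(z)-G_x(z')=(z'-z)f_x\sum_{j\ge0}(P_jf)_x=(z'-z)\frac{\alpha+o(1)}{1-\mu(z,z')}, \tag{5.4}
\]
where $o(1)$ is a vector that is small in every $\|\cdot\|_q$. The series converges, so $\mu(z,z')<1$, and by continuity $\mu(z,z)\le1$. By (5.3) and (5.4), the vector $v=\log(G(z)/G(z'))$ satisfies $\|v-\bar v\|_q=o(\bar v)$. So (5.2) yields, for every $z''\in[z_*,4]$,
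\[
\log\mu(z,z'')-\log\mu(z',z'')=(1+o(1))\bar v. \tag{5.5}
\]
Taking $z''=z$, we get $1-\mu(z,z')\ge c\bar v$. By (5.4), $\bar v\asymp(z'-z)/(1-\mu(z,z'))$. Hence $\bar v^2\le C(z'-z)$ and $1-\mu(z',z')\ge1-\mu(z,z')\ge c(z'-z)$. This proves (a).

Let $z_*=\rho$, and suppose that $\mu(\rho,\rho)<1$. Consider the finite system $g_{xy}=(z-\sum_{u\ne y}w_{xu}g_{ux})^{-1}$ at $z=\rho$. By (3.2), the entries of the $j$-th power of the Jacobian of its right-hand side are at most $C\max P_j$, which tends to zero as $j\to\infty$. By the implicit function theorem, all $g_{xy}$ and $G_x$ are analytic at $\rho$. This contradicts Pringsheim's theorem. So $\mu(\rho,\rho)=1$. Hence $\bar G(\rho)\to1$, and $\rho\to2$ by (5.3).

For the pair $\rho<z=\rho+o(1)$, (5.4) and (5.5) now give
\[
\bar v\sim\bar G(\rho)-\bar G(z)\sim\frac{z-\rho}{1-\mu(\rho,z)}\sim\frac{z-\rho}{\bar v}.
\]
So $\bar v\sim\sqrt{z-\rho}$. Applying (5.5) in each variable completes the proof of (b). $\square$

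\subsection{Concentration of the weights}

The sums $r'_x=\sum_{y\le n/2}w_{xy}$, $x>n/2$, are independent. By (2.2), $\P\{r'_x>2\}\le1/n$ for large $n$. Restarting the sum each time it has gained more than $2$, we get $\P\{r'_x>3m\}\le n^{-m}$. With $\tau=\frac14\log n$, this gives $\E e^{\tau r'_x}\le n$ and hence $\E e^{\tau w_{12}}\le1+3n^{-1}\log n$. We have $e^{\theta u}-1-\theta u\le\theta^2(e^u-1)$ for $u\ge0$ and $|\theta|\le1$. So Chernoff's bound yields, for deterministic $|c_y|\le1$ and $0<a\le1$,
\[
\P\Big\{\sum_yc_y(w_{xy}-\E w_{xy})>a\Big\}\le n^{-a^2/192}. \tag{5.6}
\]
We also get $\E r_x^m\le C^m$ for $m=\lfloor\log n\rfloor$.

Seginer's theorem \cite{Se} concerns a matrix $X$ with independent identically distributed centered entries. It states that $\E\|X\|^m$ is at most $C^m$ times the $m$-th moment of the largest Euclidean norm of a row or a column, when $m$ is at most twice the logarithm of the larger dimension. It extends to symmetric matrices with zero diagonal, because such a matrix is twice the average of its parts across a random bipartition. The rows of $w-\E w$ have squared norms at most $\eps(r_x+2)$. Therefore
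\[
\P\{\|w-\E w\|>\eps^{1/4}\}\le(C\eps^{1/4})^m, \tag{5.7}
\]
which is smaller than every power of $1/n$.

\subsection{Proof of Lemma 3.4}

Put $a=\delta/20$ and $3c_1=(a/2K)^2/192$. For any weight $w$, let $z_*(w)$ be the infimum of the $z>\rho(w)$ such that
\[
\max_xG_x(z)\le K,\qquad \frac1n\sum_x(G_x(z)-1-3a)_+\le n^{-c_1}. \tag{5.8}
\]
Let $w^{(x)}$ be $w$ with row and column $x$ set to zero. Let $F^x$ be the vector $G$ for $w^{(x)}$, evaluated at $z_*(w^{(x)})$. It satisfies (5.8) and is independent of row $x$. By monotonicity, $z_*(w^{(x)})\le z_*(w)$, and $G_y(z;w^{(x)})\le F_y^x$ for $z\ge z_*(w)$.

We work on the event $\{\max r_x\le2-\delta\}$ and discard events of probability $n^{-c}$. By (5.7), $w$ is tame. So are all $w^{(x)}$, since $\|w-w^{(x)}\|\le\sqrt{2\eps}$. Thus $z_*\le3$, and Lemma 3.3(a) gives $\bar F^x\le1+o(1)$. Put $\Sigma_x=\sum_yw_{xy}F_y^x$. We claim that
\[
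\Sigma_x\le(1+4a)r_x+a\ \hbox{ for all }x,\qquad \Sigma_x\le1+a\ \hbox{ for all but }n^{1-2c_1}\hbox{ indices }x. \tag{5.9}
\]
The terms of $\Sigma_x$ with $F_y^x>1+4a$ are at most $K\eps$, and their total conditional mean is $O(n^{-c_1})$. They add up to more than $a$ with probability at most $(Cn^{-c_1})^{a/(K\eps)}\le n^{-10}$. This gives the first claim. The second follows from (5.6) and Markov's inequality.

Let $z=z_*(w)+n^{-1/2}$. The difference $g_{yx}(z)-G_y(z;w^{(x)})$ counts the closed walks in a branch of the tree that visit another vertex over $x$. Let $\g$ be the path from $y$ to such a vertex. By (3.3), the closed walks visiting it have total weight at most $G_yt_\g$. Since $w_{xy}G_y\le Ct_{xy}$, Lemmas 3.2 and 3.3(a) give
\[
\sum_yw_{xy}g_{yx}(z)-\Sigma_x\le C\sum_{j\ge1}P_j(x,x)\le\frac{C\psi_x^2}{n(1-\mu(z,z))}+o(1)=o(1).
\]
Hence $1/G_x(z)\ge2-\Sigma_x-o(1)$. By (5.9), $G_x(z)\le2/\delta$ for all $x$, and $G_x(z)\le1+2a$ for all but $n^{1-2c_1}$ indices. By Lemma 3.3(a), $G_x(z_*)\le G_x(z)+n^{-1/4+o(1)}$. So both inequalities (5.8) are strict at $z_*$. By continuity this is possible only if $z_*=\rho$. $\square$

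\subsection{Proof of Lemma 3.5}

The expected sum over the simple cycles is at most $\sum_{j\le2L}(2C_0)^j=n^{o(1)}$, which gives the second statement.

For the first, fix $u,v$ and start from the graph with the vertices $u,v$ and no edges. Suppose that some heavy path from $u$ to $v$ is not contained in the current graph. Follow it from its first new edge until it meets a vertex already present, and add this piece. The piece is heavy and has $j\le L$ new edges and $j-1$ new vertices. Given $j$ distinct edges form a heavy piece with probability at most $n^{0.7}(2C_0/n)^j$. So the expected number of choices of $u$, $v$ and seven successive pieces is at most
\[
n^2\big(L(7L+2)^2(2C_0)^Ln^{-0.3}\big)^7=o(1).
\]
If the procedure stops earlier, all heavy paths from $u$ to $v$ lie in a graph of bounded degree. Their number is then at most $C^L=n^{o(1)}$. $\square$

\section{Erd\H os--R\'enyi graphs and proof of Theorem 2.3}

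The notation of this section is local. Put $p=d/n$ and $w=b/d$. Fix a sign, and let $H_{xy}=\pm(b_{xy}-p)/\sqrt d$ for $x\ne y$, and $H_{xx}=0$. By (4.8) we can choose $\delta$ with $\P\{r_1>2-2\delta\}\le n^{-1-c}$. Let $K=3/\delta$ and $\CR=\{\max r_x\le2-\delta\}$. We write $X\prec Y$, or $X=O_\prec(Y)$, for $|X|\le n^{o(1)}Y$. In particular $d\prec1$. The Euclidean norm is $|\cdot|$.

Let $R=(z-H)^{-1}$ and $m_k=n^{-1}\Tr R^k$. Let $h$ be column $x$ of $H$, let $H^{(x)}$ be the minor without $x$, and let $R^{(x)}$ be its resolvent, completed by zeros. Then
\[
\frac1{R_{xx}}=z-h^{\sf T}R^{(x)}h,\qquad R^{(x)}h=\frac{Re_x}{R_{xx}}-e_x,\qquad R-R^{(x)}=\frac{Re_xe_x^{\sf T}R}{R_{xx}}. \tag{6.1}
\]

\subsection{Bounds above the spectrum}

\st{Lemma 6.1} {\it There is a permutation invariant event $\CE\subset\CR$ with $\P(\CR\setminus\CE)\le n^{-10}$ on which the following holds for $H$ and for all its minors $H^{(y)}$. We have $\|H\|\le C_1$. For all $x$ and all $z\in[\l_1(H)+n^{-0.7},C_1+2]$, the vector $\diag R$ satisfies (5.3), and}
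\[
R_{xx}\le K,\qquad \frac1{R_{xx}}=z-\sum_yw_{xy}R^{(x)}_{yy}+o(1),\qquad (R^k)_{xx}\prec m_k\quad(k=2,3).
\]

\pf We treat $H$; the proof for the minors is the same. By Subsection 5.3 we may assume that $\|H\|\le C_1$ and that $w$ is tame. It suffices to consider $z$ in a grid of step $n^{-2}$. For sets determined by $H^{(x)}$ and fixed $\eta>0$, binomial tail bounds give the following outside probability $n^{-30}$:
\begin{itemize}
\item[(i)] $x$ has $o(d)$ neighbors in a set of density $o(1)$;
\item[(ii)] $x$ has at most $C_\eta$ neighbors in a set of density $n^{-\eta}$, and its neighborhood contains at most $C_\eta$ disjoint pairs from a set of pairs of density $n^{-\eta}$.
\end{itemize}
We descend along the grid from $C_1+2$, so at each step we know that $\max R_{yy}\le2K$. Then $\sum_{y'}(R^{(x)}_{yy'})^2\le2Kn^{0.7}$. Hence in each row of $R^{(x)}$ the mean modulus is $O(n^{-0.15})$, and the entries of modulus above $n^{-0.1}$ have density $O(n^{-0.1})$. By (ii), only $O(1)$ such entries join two different neighbors of $x$. We conclude that
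\[
\max_y|(R^{(x)}h)_y|=O(d^{-1/2}),\qquad h^{\sf T}R^{(x)}h=\sum_yw_{xy}R^{(x)}_{yy}+O(1/d).
\]
By (6.1), $1/R_{xx}=z-\sum_yw_{xy}R_{yy}+o(1)$. As in Subsection 5.2, this gives (5.3), $z\ge2-o(1)$ and $m_1\le1+o(1)$. So the set $\{y:R^{(x)}_{yy}>1+\delta/10\}$ has density $o(1)$. By (i), $1/R_{xx}\ge2-(1+\delta/10)r_x-o(1)\ge\delta/2$. This closes the induction.

Let $\Gamma_k=\max_y(R^k)_{yy}$. H\"older's inequality gives $\Gamma_2^2\le C\Gamma_3$ and $m_2^2\le Cm_3$. Differentiating (6.1), we see that the entries of $(R^{(x)})^k$ are at most $C\Gamma_k$, and that
\[
(R^k)_{xx}=R_{xx}^2\,h^{\sf T}(R^{(x)})^kh+m_kc_{k,x},\qquad c_{2,x}=\frac{R_{xx}^2}{m_2},\quad c_{3,x}=\frac{((R^2)_{xx})^2}{R_{xx}m_3}. \tag{6.2}
\]
By interlacing, the diagonal entries of $(R^{(x)})^k$ that exceed $n^\eta m_k$ have density at most $n^{-\eta}$. By (ii) and the triangle inequality,
\[
\big(h^{\sf T}(R^{(x)})^kh\big)^{1/2}\le C_\eta(\Gamma_k/d)^{1/2}+C(dn^\eta m_k)^{1/2}.
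\]
Inserting this in (6.2), first for $k=2$ and then for $k=3$, we get $\Gamma_k\le n^{C\eta}m_k$. Since $\eta$ is arbitrary, the lemma follows. $\square$

\subsection{The extreme eigenvalue is not isolated}

Let $M$ be $n^{0.3}$ or $2n^{0.3}$. Let $\Lambda=\Lambda_M$ be the point $z>\l_1(H)$ at which $m_2=M$. Then $(nM)^{-1/2}\le\Lambda-\l_1\le M^{-1/2}$, so Lemma 6.1 applies near $\Lambda$. From now on all quantities are evaluated at $\Lambda$. Put
\[
\vartheta=M^3/m_3,\qquad D_k=R^k/\Tr R^k,\qquad \zeta=n^{-0.35}.
\]
For a spectrum with a square root edge, $\vartheta$ is of order one.

\st{Lemma 6.2} {\it With probability at least $1-n^{-c}$ we have $n^{-0.01}\le\vartheta\le n^{0.01}$.}

\pf {\it Removal of a vertex.} A hat marks a quantity computed from $H^{(x)}$ at its own point $\hat\Lambda$. On $\CE$ we have $\|R\|^k\le nm_k$, $cM^2\le m_3\le M\|R\|$, and
\[
|Re_x|^2\prec M,\qquad |R^2e_x|^2\prec m_3\|R\|,\qquad |R^3e_x|^2\prec m_3\|R\|^3.
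\]
By (6.1), $R^k-(R^{(x)})^k$ is a combination of the matrices $R^ie_xe_x^{\sf T}R^j$, $i,j\ge1$, $i+j\le k+1$, with coefficients $\prec m_{k+2-i-j}$. So its trace norm is $\prec M$ for $k=1$, and $\prec nm_k\zeta$ for $k=2,3$. Moreover, $n(m_2-m_2^{(x)})=(\log R_{xx})''\prec m_3$ and $m_2'=-2m_3$. Hence $\Lambda-\hat\Lambda\prec1/n$. Such a shift multiplies each eigenvalue of $R$ by $1+O_\prec(\zeta)$. Therefore, for $k=2,3$,
\[
|\log(\vartheta/\hat\vartheta)|+\Tr|D_k-\hat D_k|+\|\diag(R-\hat R)\|_2\prec\zeta. \tag{6.3}
\]
The second identity (6.1) shows that $R_{xx}(R^{(x)})^kh-R^ke_x$ is a combination of the vectors $R^ie_x$, $1\le i<k$, with coefficients $\prec m_{k+1-i}$. Together with (6.2), this gives
\[
n(D_k)_{xx}=R_{xx}^2\,nh^{\sf T}\hat D_kh+c_{k,x}+O_\prec(\zeta), \tag{6.4}
\]
\[
\sqrt n\,|D_ke_x-R_{xx}\hat D_kh|\prec n^{-1/3}(1+\vartheta). \tag{6.5}
\]
Note that $n|D_ke_x|^2\le n(D_k)_{xx}\prec1$ and $\vartheta\le CM$.

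{\it Averaging over a row.} Write $\E_x$ for the expectation over row $x$, and $\E_\CE X=\E[1_\CE X]$. Put $\omega=n^{-1/3}(1+\E_\CE\vartheta)$. Let $\hat\CE\supset\CE$ be the event that the graph without $x$ has degrees at most $(2-\delta)d$ and that $H^{(x)}$ itself satisfies the bounds of Lemma 6.1. If $\CR$ fails, at most $2d+2$ vertices can restore it by their removal. By symmetry, $\P(\hat\CE\setminus\CE)\prec1/n$. For a vector $v$ independent of the row,
\[
\E_x(h^{\sf T}\hat D_kv)^2\le\|v\|_2^2,\qquad \E_x(nh^{\sf T}\hat D_kh-1)^2\le\frac{\|n\diag\hat D_k\|_2^2}d+2\Tr\hat D_k^2+p^2. \tag{6.6}
\]
So in the expectations below we can pass between $\CE$ and $\hat\CE$ at the cost $O_\prec(n^{-1/2})$.

Let $u=\max(\Lambda-d^{-1}\sum_yb'_yR_{yy},\,1/(2K))$, where the $b'_y$ are new independent Bernoulli variables with mean $p$. We realize $\hat u$ with the true row $b_{xy}$. The off-diagonal part of $h^{\sf T}\hat Rh$ has conditional variance at most $2M/n$. Hence
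\[
\E_\CE|R_{xx}-1/\hat u|\prec\zeta. \tag{6.7}
\]
On $\CE$ we have $\hat u\ge3/(4K)$. So the conditional probability $\tau$ of the opposite inequality satisfies $\E_{\hat\CE}\tau\prec1/n$.

Let $\cal B$ be the space of bounded analytic functions on $|g|<4K$ that are real on the real axis, with the supremum norm. For $\phi\in\cal B$ and $l=1,2$, put
\[
\phi_l(u)=u^{-l}\phi(1/u),\qquad (T_l\phi)(g)=\E'[\phi_l(u-g/d)-\phi_l(u)],
\]
where $\E'$ is the average over $b'$. By Cauchy's inequalities, $\|T_l\|\le C/d$, and on $\CE$ we have $\|T_l-\hat T_l\|\prec\zeta$ by (6.3). Conditioning on $b_{xy}=0$ leaves the law of $\hat u$ unchanged, and conditioning on $b_{xy}=1$ shifts it by $-\hat R_{yy}/d$, both up to $O(p+\tau)$ in total variation. Thus on $\hat\CE$, for $\|\phi\|\le C$ and $y\ne y'$,
\begin{align*}
\E_x[\phi_1(\hat u)h_y]&=\pm\sqrt d\,n^{-1}\big(\hat T_1\phi(\hat R_{yy})+O(p+\tau)\big),\tag{6.8}\\
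\E_x[\phi_2(\hat u)h_y^2]&=n^{-1}\big(\E_x\phi_2(\hat u)+\hat T_2\phi(\hat R_{yy})+O(p+\tau)\big),\tag{6.9}\\
\E_x[\phi_2(\hat u)h_yh_{y'}]&=d\,n^{-2}\big(\Phi(\hat R_{yy},\hat R_{y'y'})+O(p+\tau)\big).\tag{6.10}
\end{align*}
Here $\Phi(g,g')$ is the mean of the mixed second difference of $\phi_2$ with the steps $-g/d$ and $-g'/d$. It is analytic and bounded by $C$ for $|g|,|g'|\le8K$.

{\it Off-diagonal sums.} For $k=2,3$ put
\[
I_k(\phi,f)=\frac1n\sum_{x,y}\phi(R_{xx})(D_k)_{xy}f(R_{yy}).
\]
Let $f\in\cal B$ be deterministic, $\|f\|\le1$, and let $\phi=(1\mp\sqrt d\,T_1)^{-1}f$. By symmetry we can fix $x$ in $\E_\CE I_k(\phi,f)$. We use (6.3), (6.5) and (6.7) to pass to quantities with hats, average over the row by (6.8), and remove the hats by (6.3). This gives
\[
\E_\CE I_k(\phi,f)=\E_\CE I_k(\pm\sqrt d\,T_1\phi,f)+O_\prec(\omega),
\]
that is, $\E_\CE I_k(f,f)\prec\omega$. The form $I_k$ is non-negative, so $\E_\CE|I_k(g^i,g^j)|\prec(4K)^{i+j}\omega$. Expanding $\Phi$ in its Taylor series, we see that the terms (6.10) contribute $O_\prec(\omega)$, in mean absolute value, to $\E_x[\phi_2(\hat u)\,nh^{\sf T}\hat D_kh]$.

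{\it Diagonal sums.} Now take $\phi=(1-T_2)^{-1}1=1+O(1/d)$. Put $Y_k=\sum_x\phi(R_{xx})(D_k)_{xx}$ and $c_k=n^{-1}\sum_x\phi(R_{xx})c_{k,x}$. Let $\chi\in[0,1]$ be a $1$-Lipschitz function of $\log\vartheta$. Multiply (6.4) by $\chi\phi(R_{xx})$ and proceed in the same way, using (6.9). Since $T_2\phi=\phi-1$ and $\Tr D_k=1$,
\[
\E_\CE[\chi Y_k]=\E_\CE\big[\chi\,(\E'\phi_2(u)+Y_k-1+c_k)\big]+O_\prec(\omega).
\]
The terms $Y_k$ cancel. Subtracting the equations for $k=2$ and $k=3$, we obtain
\[
\E_\CE[\chi\,(Mc_2-Mc_3)]\prec n^{-1/30}(1+\E_\CE\vartheta).
\]
By (6.2), Jensen's inequality and Lemma 6.1, $Mc_2\asymp1$ and $c\vartheta\le Mc_3\prec\vartheta$. With $\chi=1$ we get $\E_\CE\vartheta\le C$, which gives the upper bound on $\vartheta$. Next let $\chi=1$ for $\vartheta\le n^{-0.01}$ and $\chi=0$ for $\vartheta\ge en^{-0.01}$. Then $\E_\CE\chi\prec n^{-1/30}$, which gives the lower bound. $\square$

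\medskip
From now on $M=n^{0.3}$ and $D=D_3$. Let $\CE'\subset\CE$ be the event on which Lemma 6.2 holds for $M$ and for $2M$. On $\CE'$,
\[
\Lambda_M-\l_1(H)\ge\Lambda_M-\Lambda_{2M}\ge\frac M{2m_3(\Lambda_{2M})}\ge cn^{-0.61},
\]
and therefore $\Tr D^2\le\|D\|\le Cn^{-0.06}$. So a fixed number of eigenvalues contribute $o(m_3)$ to $m_3$. Hence $m_3\le2M/(\Lambda-\l_j(H))$ for fixed $j$, that is,
\[
0<\Lambda-\l_j(H)\le2n^{-0.59}. \tag{6.11}
\]

\subsection{Fluctuations of the smoothed edge}

Let $W=\E_{\CE'}\|n\diag D\|_2^2$. By (6.3), (6.4) and (6.6),
\[
\E_{\CE'}(nD_{xx}-R_{xx}^2)^2\le CW/d+o(1).
\]
So $W$ is bounded, and the left-hand side tends to zero. The mean of $n\diag D$ is $1$. By (5.3), we conclude that $\Lambda\to2$ in probability and
\[
\E_{\CE'}\big(\|n\diag D-1\|_2^2+\|\diag R-1\|_2^2\big)\to0. \tag{6.12}
\]

Add an absent edge $\{x,y\}$ to a graph from $\CE$. This multiplies $\det(z-H)$ by
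\[
\Theta(z)=(1\mp R_{xy}/\sqrt d)^2-R_{xx}R_{yy}/d.
\]
For $z\ge\l_1+n^{-0.7}$ we have $\Theta=1+o(1)$, so no eigenvalue appears there. The function $nm_2$ increases by $-(\log\Theta)''\prec m_3$, and $(\log\Theta)'''\prec m_3\|R\|$. So $n\Lambda$ increases by $-(\log\Theta)''/(2m_3)+O_\prec(\zeta)$, which equals
\[
\frac{1+o(1)}d\,(nD_{xx}R_{yy}+nD_{yy}R_{xx})+O(n|D_{xy}|)+O_\prec(\vartheta/M+\zeta).
\]
This is $\prec1$ on all of $\CE$. At the same time $n\bar r$ increases by $2/d$. Let $\nabla_{xy}$ be the increment of $F=\Lambda-\bar r$. By (6.12), the bound on $\Tr D^2$ and $\P(\CE\setminus\CE')\le n^{-c}$, we have $\sum_{x,y}\E_\CE\nabla_{xy}^2=o(d^{-2})$, where the sum is over the absent edges.

Let $F_0$ be a median of $F$. Let $f$ equal $\sqrt{nd}\,(F-F_0)$, truncated to $[-1,1]$, on $\CR$, and zero elsewhere. An added edge leads out of $\CR$ only if one of its ends has $r_x>2-2\delta$. The Efron--Stein inequality gives
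\[
{\rm Var}\,f\le p\,nd\cdot o(d^{-2})+Cnd\,\P\{r_1>2-2\delta\}+Cnd\,\P(\CR\setminus\CE)=o(1).
\]
Hence $\Lambda=F_0+\bar r+o_\P((nd)^{-1/2})$. By (6.11) the same holds for $\l_j(H)$.

The matrix $(b+p\,{\rm Id})/\sqrt d$ differs from $\pm H$ by a non-negative matrix of rank one. By interlacing, the expansion passes to $\l_{j+1}(b)/\sqrt d$ for the upper sign and to $-\l_{n+1-j}(b)/\sqrt d$ for the lower sign. Finally, $\sqrt{nd/2}\,(\bar r-1)$ converges in law to $\cal N$. Theorem 2.3 is proved, with $\beta_n^\pm=F_0+1$.

\section{Summary}

We have determined the edge statistics of Wigner matrices with small symmetric entries and an arbitrary dependence of the law on $n$, up to the threshold at which a row creates an outlier. The whole influence of the law is contained in one number, the norm $\rho$ of the covering tree. Around $\rho$ the extreme eigenvalues form the Airy process. For dilute matrices $\rho$ itself is asymptotically Gaussian, and its fluctuations dominate when $d\ll n^{1/3}$.

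For the adjacency matrix of the Erd\H os--R\'enyi graph we have proved the leading, Gaussian, order of the fluctuations. We have not proved that the Airy process appears at the next order, because Sections 3 and 4 need the random signs. We expect that it does, with the same centering $\rho$, when $b_*\log n<d\le n^{o(1)}$. The critical window $d=(b_*+o(1))\log n$ is also not treated here.

\end{document}
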